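\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}
\setlist[enumerate]{label=\alph*)}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Var}{\operatorname{Var}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypo}[theorem]{Assumption}

\title{Stochastic equations with an arbitrary maximal monotone drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

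\begin{abstract}
We prove that $\dd X+AX\,\dd t\ni\dd N$ is well posed for every maximal monotone operator $A$ on a separable Hilbert space and every semimartingale $N$. No interior point, coercivity, growth bound, compactness or compatibility between $A$ and $N$ is assumed. Solutions are characterized by scalar inequalities and satisfy It\^o's inequality for the squared distance. For continuous noise we also prove a Trotter--Kato theorem.

Together with a stochastic Bihari--LaSalle inequality, this gives unique global solutions of L\'evy driven path-dependent equations under one-sided Osgood conditions. The drift may contain any maximal monotone operator. The noise coefficient may be an unbounded operator, and equality is allowed in the monotonicity condition.
\end{abstract}

\noindent\textbf{MSC2020 subject classifications:} 60H15, 47H05, 47J35, 34K50, 60H10

\tableofcontents

\section{Introduction}
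This article is about how little besides monotonicity is needed to solve a stochastic equation. We explain how the question arises from stochastic Gronwall inequalities, describe the known partial answers, and then state ours.

\bigskip
\textbf{One-sided conditions as motivation:} Let $X$ and $X'$ solve the path-dependent SDE $\dd X=f(t,X)\dd t+g(t,X)\dd W$ in $\R^d$ with the same initial value, and suppose that
\[
2\ip{x(t)-x'(t)}{f(t,x)-f(t,x')}+|g(t,x)-g(t,x')|^2\le\eta\Big(\sup_{u\le t}|x(u)-x'(u)|^2\Big).
\]
Then $U=|X-X'|^2$ satisfies $U_t\le\int_0^t\eta(\sup_{v\le u}U_v)\dd u+M_t$ with a local martingale $M$. This forces $U=0$. For linear $\eta$ the conclusion is due to von Renesse and Scheutzow \cite{RS} and Mehri and Scheutzow \cite{MS}; see \cite{GeissConvex} for sharp constants. Geiss \cite{Geiss} proved it for every $\eta$ that satisfies Osgood's condition. Solutions are also constructed in \cite{RS,MS,Geiss}, for a continuous, locally bounded drift in finite dimension.

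The computation above uses none of these three restrictions. Formally it survives if we work in a Hilbert space $H$ and subtract from the drift any monotone operator $A$, such as a nonlinear elliptic operator or the normal cone of a convex constraint. Without noise the formal argument is backed by a complete theory: by the work of K\=omura, B\'enilan and Brezis \cite{Komura,Benilan,Brezis}, the inclusion $\dot x+Ax\ni h$ is well posed for \emph{every} maximal monotone $A$ and every integrable $h$. We ask whether the same is true of
\begin{equation}\label{eq:main}
\dd X_t+AX_t\,\dd t\ni\dd N_t,\qquad X_0=\xi,
\end{equation}
when $N$ is a semimartingale, for instance an $H$-valued Wiener process.

\bigskip
\textbf{Results in the literature on monotone stochastic equations:} All answers known to us need more than maximal monotonicity. They are of three kinds.

The variational theory of Pardoux \cite{Pardoux} and Krylov and Rozovskii \cite{KR} requires a Gelfand triple in which the operator is coercive and has a matching growth bound. This remains so in its locally monotone extension \cite{RSZ}.

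A second approach goes back to the Skorokhod problem and assumes that the domain $D(A)$ has an interior point. See Tanaka \cite{Tanaka} and C\'epa \cite{Cepa} for $\R^d$, Maticiuc, R\u{a}\c{s}canu and S\l omi\'nski \cite{MRS} for jumps, and Zhang \cite{Zhang} for infinite dimension. The work closest to ours is that of R\u{a}\c{s}canu \cite{Rascanu}. He assumes a Banach space $E$, densely embedded in $H$, and an estimate
\begin{equation}\label{eq:rascanu}
\rho\,|y|_{E^*}\le\ip{y}{x-\bar z}+c(1+|x|^2)\qquad\text{for all }y\in Ax,
\end{equation}
with $\rho>0$ and $\bar z\in H$. He solves \eqref{eq:main} for continuous $E$-valued inputs, passes to $H$-valued martingales by approximation, and adds Lipschitz coefficients.

The third approach treats particular classes of singular operators, such as the total variation flow, through regularized equations with additional a priori estimates. This leads to limit solutions or to stochastic variational inequalities; see \cite{BR,GT14,GR}, and \cite{GT16} for stability.

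\bigskip
\textbf{Results of this article:} We show that no additional hypothesis is needed. Let $\Pi$ be the projection onto the convex set $C=\overline{D(A)}$, and let $P$ be the orthogonal projection onto the closed linear span of $C-C$. The following is a special case of Theorem \ref{thm:main}.

\begin{theorem}[Well-posedness for every maximal monotone operator]
Let $A$ be maximal monotone on a separable Hilbert space $H$, let $N$ be an $H$-valued semimartingale, and let $\xi$ be $\F_0$-measurable with values in $C$. There is exactly one adapted c\`adl\`ag process $X$ in $C$ such that $X_0=\xi$, $X_t=\Pi(X_{t^-}+\Delta N_t)$ and
\[
\dd|X-z|^2\le2\ip{X_--z}{\dd N-y\,\dd t}+\dd[PN]\qquad\text{whenever }y\in Az.
\]
Any two such processes, with inputs $N$ and $N'$, satisfy
\[
\dd|X-X'|^2\le2\ip{X_--X'_-}{\dd(N-N')}+\dd[N-N'].
\]
\end{theorem}

The last inequality is exactly what a stochastic Gronwall argument needs. In Theorem \ref{thm:sde} we use it to extend \cite[Corollary 4.3]{Geiss} to Hilbert spaces, with an arbitrary maximal monotone operator in the drift and with noise coefficients that may contain, for example, the gradient of the solution. Theorem \ref{thm:stab} gives stability under perturbations of $A$.

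Our starting point is that an estimate like \eqref{eq:rascanu} holds automatically along any finite family of chords $z-z'$ of $D(A)$; see Lemma \ref{lem:key}. These chords span a dense subspace of the directions in which $X$ can move. The other new steps are a comparison lemma, which yields uniqueness from constant test points, and a reduction of unbounded noise coefficients to a fixed point problem for a nonexpansive map.

Several ingredients are borrowed. Treating good inputs first and closing with It\^o's inequality is the scheme of \cite{Rascanu}. The notion of solution is modelled on the integral solutions of \cite{Benilan}, and the pathwise bound in Lemma \ref{lem:var}\,a) follows \cite{Tanaka,Cepa}. The Euler argument adapts \cite{Krylov,RS,Geiss}, with variable steps in the spirit of \cite{Martin}.

\section{Notation, assumptions and overview}
Throughout, the filtration of $(\Omega,\F,\PP,(\F_t)_{t\ge0})$ is complete and right-continuous, and $H$ and $G$ are real separable Hilbert spaces.

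\subsection{Notation}
\textbf{Operators:} We identify $A$ with its graph in $H\times H$. It is monotone if $\ip{y-y'}{x-x'}\ge0$ for all $(x,y),(x',y')\in A$, and maximal monotone if in addition it has no proper monotone extension. For $\lambda>0$ put
\[
J_\lambda=(I+\lambda A)^{-1},\quad A_\lambda=\lambda^{-1}(I-J_\lambda),\quad C=\overline{D(A)},\quad V=\operatorname{span}\big(D(A)-D(A)\big).
\]
By \cite[Chapter II]{Brezis}, $J_\lambda$ is $1$-Lipschitz on $H$, $A_\lambda$ is maximal monotone and $\lambda^{-1}$-Lipschitz, and $(J_\lambda x,A_\lambda x)\in A$. Moreover $C$ is convex, and $J_\lambda x$ tends to the projection $\Pi x$ of $x$ onto $C$ as $\lambda\to0$. The orthogonal projection onto $\overline V$ is denoted by $P$.

\medskip\noindent
\textbf{Processes:} A semimartingale is the sum of a locally square integrable martingale and an adapted process of finite variation, both c\`adl\`ag and starting at $0$. Its scalar quadratic variation is $[N]$. We write $\Var_T$ for the variation on $[0,T]$, and $|x|^*_t=\sup_{u\le t}|x_u|$, $|x|^*_{t^-}=\sup_{u<t}|x_u|$. An inequality between differentials means that almost surely the integrated inequality holds on every interval $(s,t]$.

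\medskip\noindent
\textbf{Convergence:} We abbreviate locally uniform convergence in probability by ucp. For semimartingales, $N^n\to N$ means $\|N^n-N\|_T\to0$ for all $T$, where
\[
\|N\|_T=\E\big[1\wedge[N]_T^{1/2}\big]+\sup_\phi\E\Big[1\wedge\Big|\int_0^\cdot\ip{\phi}{\dd N}\Big|^*_T\Big]
\]
and $\phi$ runs through the predictable $H$-valued processes with $|\phi|\le1$.

A \emph{pair} $(X,S)$ consists of an adapted c\`adl\`ag process $X$ in $H$ and a predictable process $S$ in $G$ with locally square integrable paths. We identify processes $S$ that agree $\dd t\otimes\PP$-a.e. Convergence of pairs refers to the distances
\[
d_T\big((X,S),(X',S')\big)=\E\big[1\wedge\big(|X-X'|_T^*+\|S-S'\|_{L^2(0,T;G)}\big)\big],\qquad T>0.
\]
The space of pairs is complete.

\subsection{Assumptions}
To allow unbounded noise coefficients later, we keep track of a quantity $Bx$ that is controlled by the dissipation of $A$. The model case is $A=-\Delta$, $B=\sqrt2\,\nabla$. The choice $G=\{0\}$, $B=0$ is always possible, so this does not restrict $A$.

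\begin{defi}[Assumption $\mathcal M$]
We say that $(A,B)$ satisfies $\mathcal M$ if $A$ is maximal monotone on $H$ and the map $B\colon D(A)\to G$ obeys
\[
|Bx-Bx'|^2\le2\ip{y-y'}{x-x'}\qquad\text{for all }(x,y),(x',y')\in A.
\]
\end{defi}

Since $x=J_\lambda x+\lambda A_\lambda x$, the operators $(A_\lambda,BJ_\lambda)$ then satisfy $\mathcal M$ too. In particular $BJ_\lambda$ is $\sqrt{2/\lambda}$-Lipschitz, and $Bz=BJ_1(z+y)$ depends continuously on $(z,y)\in A$.

\begin{defi}[Solution]\label{def:sol}
Let $\xi$ be $\F_0$-measurable with values in $C$ and let $N$ be a semimartingale in $H$. A pair $(X,S)$ is a solution of \eqref{eq:main} with data $(\xi,N)$ if $X$ is $C$-valued, $X_0=\xi$, almost surely
\begin{equation}\label{eq:jump}
X_t=\Pi(X_{t^-}+\Delta N_t)\qquad\text{for all }t>0,
\end{equation}
and for every $(z,y)\in A$
\begin{equation}\label{eq:def}
\dd|X-z|^2+|S-Bz|^2\dd t\le2\ip{X_--z}{\dd N-y\,\dd t}+\dd[PN].
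\end{equation}
We call $K=\xi+N-X$ the force.
\end{defi}

\begin{remark}\label{rem:def}
\leavevmode
\begin{enumerate}
\item The definition involves $N$ only through $PN$, because $C-C\subset\overline V$.
\item The null set in \eqref{eq:def} can be chosen independently of $(z,y)$, by continuity and the separability of $A$.
\item If $K=\int Y\dd t$ with $Y_t\in AX_t$, then $(X,BX)$ is a solution by It\^o's formula. For $B=0$ the same formula shows that solutions in the sense of \cite{Tanaka,Cepa} are solutions in our sense. In general, however, $K$ has infinite variation (Example \ref{ex:cube}).
\item The constant $z$ solves \eqref{eq:main} with input $ty$. Hence \eqref{eq:def} must hold for any notion of solution that includes these constants and obeys \eqref{eq:two} below.
\end{enumerate}
\end{remark}

\subsection{Overview of the results}
\begin{center}\small
\def\arraystretch{1.4}
\begin{tabular}{|p{2.3cm}|p{2.2cm}|p{4.1cm}|p{4.1cm}|}
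\hline
Reference & State space & Monotone part of the drift & Noise and other coefficients\\ \hline
\cite{RS,MS,Geiss} & $\R^d$ & continuous, locally bounded & path-dependent, one-sided conditions\\ \hline
\cite{Pardoux,KR} & Gelfand triple & hemicontinuous, coercive, matching growth & unbounded noise coefficient\\ \hline
\cite{Cepa,MRS} & $\R^d$ & domain with interior point & Lipschitz\\ \hline
\cite{Rascanu} & Hilbert space & estimate \eqref{eq:rascanu} & Lipschitz, continuous noise\\ \hline
Theorem \ref{thm:main} & Hilbert space & maximal monotone & any additive semimartingale\\ \hline
Theorem \ref{thm:sde} & Hilbert space & maximal monotone & path-dependent, one-sided Osgood, unbounded, L\'evy\\ \hline
\end{tabular}
\end{center}
Unlike the variational theory, we do not treat random or time-dependent operators $A$.

\section{Main results: Equations with additive semimartingale noise}

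\subsection{Existence, uniqueness and It\^o inequalities}

\begin{theorem}[Well-posedness]\label{thm:main}
Let $(A,B)$ satisfy $\mathcal M$. For all data $(\xi,N)$, equation \eqref{eq:main} has exactly one solution $(X,S)$. It has the following properties.
\begin{enumerate}
\item If $(X',S')$ is the solution with data $(\xi',N')$, then
\begin{equation}\label{eq:two}
\dd|X-X'|^2+|S-S'|^2\dd t\le2\ip{X_--X'_-}{\dd(N-N')}+\dd[P(N-N')].
\end{equation}
\item Let $z\in C$ and let $\psi\colon H\times G\to(-\infty,\infty]$ be lower semicontinuous with $\psi(x,s)\ge-c(1+|x|^2)$ for some $c$. If $\psi(x,Bx)\le2\ip{y}{x-z}$ for all $(x,y)\in A$, then
\begin{equation}\label{eq:energy}
\dd|X-z|^2+\psi(X,S)\dd t\le2\ip{X_--z}{\dd N}+\dd[PN].
\end{equation}
\item For every $e\in V$ the process $\ip{K}{e}$ has finite variation. Almost everywhere, $(X_t,S_t)$ lies in the closure of the graph of $B$. If $X=X'$ in a), then $S=S'$.
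\end{enumerate}
\end{theorem}

By c), we have $S_t=BX_t$ whenever $B$ is the restriction of a map with closed graph, again denoted by $B$.

\subsection{Stability}
We write $(A_n,B_n)\to(A,B)$ if for every $(z,y)\in A$ there are $(z^n,y^n)\in A_n$ with $(z^n,y^n,B_nz^n)\to(z,y,Bz)$. For $B_n=B=0$ this is pointwise convergence of the resolvents. Objects that belong to $A_n$ carry the index $n$.

\begin{theorem}[A stochastic Trotter--Kato theorem]\label{thm:stab}
Let $(A_n,B_n)\to(A,B)$, all satisfying $\mathcal M$. Let $(X^n,S^n)$ and $(X,S)$ be the corresponding solutions with data $(\xi^n,N^n)$ and $(\xi,N)$. If $N$ is continuous, $\xi^n\to\xi$ in probability and $P_nN^n\to PN$, then $(X^n,S^n)\to(X,S)$.
\end{theorem}

If $D(A)$ is not contained in a closed affine hyperplane, then $P=I$ and $P_n\to I$ strongly. In this case $N^n\to N$ suffices. In general it does not, even in $\R^2$ (Example \ref{ex:wedge}).

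\subsection{Gradient flows and reflection}

\begin{corollary}[Stochastic gradient flow of any convex functional]\label{cor:grad}
Let $\varphi\colon H\to(-\infty,\infty]$ be proper, convex and lower semicontinuous, and let $A=\partial\varphi$. For all data $(\xi,N)$ there is exactly one adapted c\`adl\`ag process $X$ in $C$ that starts at $\xi$, satisfies \eqref{eq:jump}, and obeys
\[
\dd|X-z|^2+2\big(\varphi(X)-\varphi(z)\big)\dd t\le2\ip{X_--z}{\dd N}+\dd[PN]\qquad\text{whenever }\varphi(z)<\infty.
\]
\end{corollary}

Taking $\varphi=0$ on a set and $\varphi=\infty$ outside it, we see that every semimartingale has a unique normal reflection in every nonempty closed convex subset of $H$.

\section{Application: L\'evy driven path-dependent equations in Hilbert spaces}
Let $W$ be a cylindrical Wiener process on a separable Hilbert space $\mathcal U$. Let $\tilde\mu$ be a compensated Poisson random measure with intensity $\dd t\otimes\nu$, where $\nu$ is $\sigma$-finite on a standard Borel space. Both are taken with respect to $(\F_t)$. Put $\mathcal K=L_2(\mathcal U,H)\oplus L^2(\nu;H)$, where $L_2$ denotes the Hilbert--Schmidt operators. For a predictable $g=(g^1,g^2)$ in $\mathcal K$ with locally square integrable paths, write
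\[
\int g\,\dd\W=\int g^1\dd W+\iint g^2\,\dd\tilde\mu .
\]
This is a locally square integrable martingale whose quadratic variation has compensator $\int|g|^2\dd t$.

Let $(A,B)$ satisfy $\mathcal M$ and consider
\begin{equation}\label{eq:sde}
\dd X_t+AX_t\,\dd t\ni f(t,X)\,\dd t+g(t,X,BX_t)\,\dd\W_t,\qquad X_0=\xi.
\end{equation}
The random coefficients $f(t,x)\in H$ and $g(t,x,s)\in\mathcal K$ are defined for $t>0$, $s\in G$ and c\`adl\`ag paths $x\colon[0,\infty)\to C$. They depend on $x$ only through its restriction to $[0,t)$. We assume that they are predictable whenever $s$ is fixed and an adapted c\`adl\`ag process is inserted for $x$. A solution of \eqref{eq:sde} is a pair $(X,S)$ that solves \eqref{eq:main} with
\[
N=\int f(t,X)\,\dd t+\int g(t,X,S_t)\,\dd\W_t .
\]

\begin{hypo}\label{hypo}
Let $\eta_1,\eta_2\colon[0,\infty)\to[0,\infty)$ be continuous, non-decreasing and positive on $(0,\infty)$, with
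\[
\int_0^1\frac{\dd v}{\eta_1(v)}=\int_1^\infty\frac{\dd v}{\eta_2(v)}=\infty.
\]
Let $\ell$ and $\ell^R$, $R\in\N$, be non-negative measurable adapted processes with locally integrable paths. Let $z_*\in C$, $c\ge0$ and $0\le\kappa<\gamma$. We assume
\begin{enumerate}
\item[(C0)] $\gamma|Bz|^2\le2\ip{y}{z-z_*}+c(1+|z-z_*|^2)$ for all $(z,y)\in A$,
\end{enumerate}
and, for all values of the arguments:
\begin{enumerate}
\item[(C1)] if $|x|^*_{t^-},|x'|^*_{t^-}\le R$, then
\[
2\ip{x_{t^-}-x'_{t^-}}{f(t,x)-f(t,x')}+|g(t,x,s)-g(t,x',s')|^2\le|s-s'|^2+\ell^R_t\,\eta_1\big((|x-x'|^*_{t^-})^2\big);
\]
\item[(C2)] $2\ip{x_{t^-}-z_*}{f(t,x)}+|g(t,x,s)|^2\le\kappa|s|^2+\ell_t\,\eta_2\big(1+(|x-z_*|^*_{t^-})^2\big)$;
\item[(C3)] $f(t,\cdot)$ is continuous under locally uniform convergence;
\item[(C4)] $|f(t,x)|\le\ell^R_t$ if $|x|^*_{t^-}\le R$.
\end{enumerate}
\end{hypo}

For every $z_*\in D(A)$ and every $\gamma<1$, condition (C0) follows from $\mathcal M$ with a suitable $c$. Thus it imposes nothing on $A$ when $\kappa<1$.

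\begin{theorem}[Global existence and uniqueness]\label{thm:sde}
Under Assumption \ref{hypo}, equation \eqref{eq:sde} has exactly one solution on $[0,\infty)$ for every $\F_0$-measurable $\xi$ with values in $C$.
\end{theorem}

\begin{remark}[Two special cases]
For $H=\R^d$, $A=0$ and $G=\{0\}$ we recover \cite[Corollary 4.3]{Geiss} without its moment assumptions. The initial segment is absorbed into the random coefficients.

The hypotheses of \cite{KR}, for deterministic time-independent operators, also imply ours. For $\dd X+\mathsf AX\dd t=\mathsf BX\dd W$, let $A$ be the part in $H$ of $\mathsf A+aI$ with $a$ large, and take $B=\mathsf B$, $f(t,x)=ax_{t^-}$ and $g(t,x,s)=s$. Coercivity and the growth bound give (C0) with $z_*=0$ and some $\gamma>1=\kappa$.
\end{remark}

\begin{example}
Let $\mathcal O\subset\R^d$ be any bounded open set and $H=L^2(\mathcal O)$. Let $j\colon\R^d\to[0,\infty]$ be convex and lower semicontinuous with $j(0)=0$. It may grow arbitrarily fast, or be infinite outside a convex set. Put
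\[
\varphi(u)=\int_{\mathcal O}\tfrac12|\nabla u|^2+j(\nabla u)\quad\text{for }u\in H^1_0(\mathcal O),\qquad\varphi(u)=\infty\quad\text{otherwise}.
\]
Then $A=\partial\varphi$ and $B=\sqrt2\,\nabla$ satisfy $\mathcal M$, and $S=\sqrt2\,\nabla X$ by Theorem \ref{thm:main}\,c). Consider
\[
\dd u\in\big(\Delta u+\operatorname{div}\partial j(\nabla u)\big)\dd t+\sigma(\nabla u)\,\dd W^1+\rho\Big(\sup_{r<t}\|u_r\|_{L^2}\Big)\big(h_1\dd W^2+h_2\,\dd\tilde\pi\big).
\]
Here $W^1,W^2$ are independent Brownian motions, $\tilde\pi$ is a compensated Poisson process, $h_1,h_2\in H$ are arbitrary, and $\rho(v)=v\sqrt{\log(\mathrm e+1/v)}$. The function $\sigma\colon\R^d\to\R$ is $\sqrt2$-Lipschitz with $\limsup_{|p|\to\infty}|\sigma(p)|/|p|<\sqrt2$.

Since $\rho$ is concave and $\rho(0)=0$, condition (C1) holds with $\eta_1(v)=\rho(\sqrt v)^2$. Condition (C2) holds with $z_*=0$, $\eta_2(v)=v$ and some $\kappa<1$. So Theorem \ref{thm:sde} applies.
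\end{example}

\section{Proofs}

\subsection{Two Gronwall type estimates}
We use the following standard facts on semimartingales; see \cite{Metivier} for the calculus in Hilbert spaces.
\begin{enumerate}
\item[(S1)] Let $N^n\to N$. Then $[N^n]\to[N]$ ucp. The variables $|\int_0^\cdot\ip{\phi}{\dd N^n}|^*_T$, with $n\in\N$ and predictable $|\phi|\le1$, are bounded in probability. If adapted c\`adl\`ag processes $U^n$ converge ucp to $U$, then $\int\ip{U^n_-}{\dd N^n}\to\int\ip{U_-}{\dd N}$ ucp.
\item[(S2)] If orthogonal projections $Q_m$ converge strongly to $Q$, then $Q_mN\to QN$.
\item[(S3)] Every semimartingale is a limit of semimartingales with finitely many jumps on bounded intervals.
\end{enumerate}
The first two follow from localization, Doob's inequality and dominated convergence. By (S2), the third reduces to the real case. There we truncate the series of jumps of the finite variation part, and the series of compensated single jumps, at predictable or totally inaccessible times, of the localized martingale part.

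\begin{lemma}\label{lem:stop}
Let $D$ be adapted and c\`adl\`ag in $H$, let $I\ge0$ be a continuous process, $\zeta\ge0$ a random variable and $R$ a semimartingale. If $|D_t|^2+I_t\le\zeta+2\int_0^t\ip{D_-}{\dd R}+[R]_t$ for all $t\le T$, then
\[
\E\Big[1\wedge\sup_{t\le T}\big(|D_t|^2+I_t\big)\Big]\le\E[1\wedge\zeta]+2\|R\|_T.
\]
\end{lemma}
\begin{proof}
Let $\tau=\inf\{t:|D_t|>1\}$ and $\Theta=\zeta+2|\int_0^\cdot\ip{\one_{(0,\tau]}D_-}{\dd R}|^*_T+[R]_T$. If $\tau\le T$, then $\Theta\ge|D_\tau|^2\ge1$. If $\tau>T$, the supremum is at most $\Theta$. So the left-hand side is at most $\E[1\wedge\Theta]$, which is bounded as claimed.
\end{proof}

The next lemma is a localized form of \cite[Theorem 3.11]{Geiss}.

\begin{lemma}[Stochastic Bihari--LaSalle inequality]\label{lem:BL}
Let $\eta\colon[0,\infty)\to[0,\infty)$ be continuous, non-decreasing and positive on $(0,\infty)$. Let $F$ and $I^n$ be continuous, adapted, non-negative and non-decreasing, with $F_0=0$. Suppose that adapted c\`adl\`ag processes $U^n\ge0$ satisfy
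\[
U^n_t\le I^n_t+\int_0^t\eta\big(|U^n|^*_{u^-}\big)\dd F_u+M^n_t,
\]
where the $M^n$ are local martingales starting at $0$.
\begin{enumerate}
\item If $\int_1^\infty\dd v/\eta(v)=\infty$ and $(I^n_T)_n$ is bounded in probability, then so is $(|U^n|^*_T)_n$.
\item If $\int_0^1\dd v/\eta(v)=\infty$ and $I^n_T\to0$ in probability, then $|U^n|^*_T\to0$ in probability.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\eta$ is bounded, add $(v-1)^+$ to it, so that $\eta(v)\to\infty$. For such $\eta$ and bounded $F$, the cited theorem gives the conclusion of b) when $\E[I^n_T]\to0$. When $U^n\ge1$, it also gives
\[
\E\big[\Psi(|U^n|^*_T)^{1/2}\big]\le\sqrt8\;\E\big[\big(F_T+\Psi(\E[I^n_T])\big)^{1/2}\big],\qquad\Psi(v)=\int_1^v\frac{\dd u}{\eta(u)}.
\]
Fix $a>0$. Stop $U^n,I^n,M^n$ when $F$ or $I^n$ reaches $a$, replace them by $0$ on $\{I^n_0>a\}$, and replace $F$ by $F\wedge a$. The assumed inequality is preserved, and now $F,I^n\le a$. The cited statements apply, in case a) after adding $1$ to $U^n$ and $I^n$. The probability that $U^n$ was changed on $[0,T]$ tends to $0$ as $a\to\infty$, uniformly in $n$.
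\end{proof}

\subsection{Finite variation along chords of the domain}\label{sec:chords}
By Remark \ref{rem:def}\,a), we may assume until the end of Section \ref{sec:proofmain} that all inputs satisfy $N=PN$. Fix $m\ge1$ and points $(z_0,y_0),\dots,(z_m,y_m)\in A$, and put
\[
e_i=z_i-z_0,\qquad\bar z=\frac1{m+1}\sum_{i=0}^mz_i,\qquad q(y)=\max_{1\le i\le m}|\ip{y}{e_i}|.
\]
In this subsection $c$ denotes constants that depend only on $m$ and on an upper bound for the $|z_i|$ and $|y_i|$.

\begin{lemma}\label{lem:key}
For all $(x,y)\in A$ we have $q(y)\le(m+1)\ip{y}{x-\bar z}+c(1+|x|)$.
\end{lemma}
\begin{proof}
The numbers $a_i=\ip{y-y_i}{x-z_i}$ are non-negative and differ from $\ip{y}{x-z_i}$ by at most $c(1+|x|)$. Since $\ip{y}{e_i}=\ip{y}{x-z_0}-\ip{y}{x-z_i}$, we get
\[
|\ip{y}{e_i}|\le\sum_{k=0}^ma_k+c(1+|x|)\le\sum_{k=0}^m\ip{y}{x-z_k}+c(1+|x|).\qedhere
\]
\end{proof}

We now construct \emph{test paths}. Let $\beta$ be a continuous semimartingale in $\R^m$, extended by $0$ to negative times. Fix a smooth probability density $\chi$ with support in $(0,1)$. For $\delta>0$ put
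\[
\beta^\delta_t=\int\beta_{t-\delta u}\,\chi(u)\dd u,\qquad w=\sum_i\beta^ie_i,\qquad w^\delta=\sum_i\beta^{\delta,i}e_i,\qquad r=w-w^\delta.
\]
Then $w^\delta$ is adapted and smooth, and vanishes for $t\le0$. Let $\xi$ be any $\F_0$-measurable variable in $H$. By \cite[Chapter III]{Brezis}, the pathwise problem
\begin{equation}\label{eq:test}
\dot Z+Y=\dot w^\delta,\qquad(Z_t,Y_t)\in A\text{ for a.e.\ }t,\qquad Z_0=J_{1/m}\xi,
\end{equation}
has a unique locally Lipschitz solution, and
\begin{equation}\label{eq:lip}
|\dot Z_t|\le|A_{1/m}\xi|+\int_0^t|\ddot w^\delta_u|\,\dd u\qquad\text{for a.e.\ }t.
\end{equation}
So $Y$ and $BZ=BJ_1(Z+Y)$ are locally bounded. The process $Z$ is $C$-valued. It is adapted, because $Z_t$ depends continuously on $Z_0$ and on $\dot w^\delta\in L^1(0,t;H)$.

For a solution $(X,S)$ with input $N$ define
\[
\Lambda_t=\tfrac12\big(|X_0|^2-|X_t|^2+[N]_t\big)+\int_0^t\ip{X_-}{\dd N}.
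\]
This process stands in for the undefined integral $\int\ip{X}{\dd K}$. Expanding the squares shows that \eqref{eq:def} is equivalent to
\begin{equation}\label{eq:lambda}
\dd\Lambda-\dd\ip{z}{K}\ge\Big(\ip{y}{X-z}+\tfrac12|S-Bz|^2\Big)\dd t.
\end{equation}

\begin{lemma}\label{lem:var}
\leavevmode
\begin{enumerate}
\item The integral $\int_0^Tq(Y_t)\dd t$ is bounded in terms of $m$, $T$, an upper bound for $|z_i|$, $|y_i|$ and $|Z_0|$, and the modulus of continuity of $\beta$ on $[0,T]$. The bound does not otherwise depend on $A$ or $\delta$.
\item For every solution, the processes $\Theta^i=\Lambda-\ip{z_i}{K}-\int_0^\cdot\ip{y_i}{X-z_i}\dd t$ are non-decreasing, and
\[
\Var_T\ip{K}{e_i}\le\Theta^0_T+\Theta^i_T+cT(1+|X|^*_T).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
a) Divide $[0,T]$ into intervals $[s,t]$ on which $\sum_i|\beta^{\delta,i}_u-\beta^{\delta,i}_s|\le\frac1{2(m+1)}$. Mollification does not increase the modulus of continuity, so one partition serves for all $\delta$. On such an interval $v=Z-\bar z-(w^\delta-w^\delta_s)$ satisfies $\dot v=-Y$. By Lemma \ref{lem:key},
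\[
\frac{\dd}{\dd u}|v|^2=-2\ip{Y}{Z-\bar z}+2\ip{Y}{w^\delta-w^\delta_s}\le-\frac{q(Y)}{m+1}+c(1+|v|^2).
\]
Gronwall's lemma bounds $|Z_t|$ and $\int_s^tq(Y)\dd u$ in terms of $|Z_s|$. Induction over the intervals proves a).

b) The first claim follows from \eqref{eq:lambda}. The second follows from $\Theta^i_0=0$ and
\[
\ip{K}{e_i}=\Theta^0-\Theta^i+\int_0^\cdot\big(\ip{y_0}{X-z_0}-\ip{y_i}{X-z_i}\big)\dd t.\qedhere
\]
\end{proof}

\subsection{Comparison with test paths}
By Lemma \ref{lem:var}\,b), the Stieltjes differential $\ip{r}{\dd K}=\sum_i(\beta^i-\beta^{\delta,i})\,\dd\ip{K}{e_i}$ is well defined.

\begin{lemma}[Comparison]\label{lem:comp}
Let $(X,S)$ be a solution with input $N$, let $Z$ be any test path \eqref{eq:test}, and put $D=X-Z-r$. Then
\begin{equation}\label{eq:comp}
\dd|D|^2+|S-BZ|^2\dd t\le2\ip{D_-}{\dd(N-w)}+\dd[N-w]+2\ip{r}{\dd K-Y\dd t}.
\end{equation}
\end{lemma}
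\begin{proof}
Define $\ip{Z}{\dd K}=\dd\ip{Z}{K}-\ip{\dot Z}{K}\dd t$. We first show that
\begin{equation}\label{eq:moving}
\dd\Lambda-\ip{Z}{\dd K}\ge\Big(\ip{Y}{X-Z}+\tfrac12|S-BZ|^2\Big)\dd t.
\end{equation}
By Remark \ref{rem:def}\,b), we may apply \eqref{eq:lambda} on $(u,u+h]$ with $(z,y)=(Z_u,Y_u)$ for a.e.\ $u$. Divide by $h$ and integrate over $u\in[s,t]$. With $K^h_u=h^{-1}\int_u^{u+h}K_v\dd v$, and $\Lambda^h$ defined likewise, integration by parts gives
\begin{multline*}
\big(\Lambda^h-\ip{Z}{K^h}\big)\Big|_s^t+\int_s^t\ip{\dot Z_u}{K^h_u}\dd u\\
\ge\frac1h\int_0^h\!\!\int_s^t\Big(\ip{Y_u}{X_{u+v}-Z_u}+\tfrac12|S_{u+v}-BZ_u|^2\Big)\dd u\,\dd v.
\end{multline*}
Let $h\to0$. On the left we use that $K$ and $\Lambda$ are c\`adl\`ag, and on the right that translation is continuous in $L^2$. This proves \eqref{eq:moving}.

Put $\tilde Z=Z+r$. This is a continuous semimartingale up to its initial value, with $\dd\tilde Z=\dd w-Y\dd t$. Write
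\[
\ip{X}{\tilde Z}=\ip{X_0+N}{\tilde Z}-\ip{K}{Z}-\ip{K}{r}.
\]
It\^o's product rule applies to the first term. The second is covered by the definition of $\ip{Z}{\dd K}$. The third is a finite sum of products of a finite variation process and a continuous semimartingale, so it produces no bracket. Together with the definition of $\Lambda$ we obtain
\begin{align*}
\dd\ip{X}{\tilde Z}&=\ip{X_-}{\dd\tilde Z}+\ip{\tilde Z}{\dd N}+\dd[N,w]-\ip{Z}{\dd K}-\ip{r}{\dd K},\\
\dd|X|^2&=2\ip{X_-}{\dd N}+\dd[N]-2\,\dd\Lambda,\\
\dd|\tilde Z|^2&=2\ip{\tilde Z}{\dd\tilde Z}+\dd[w].
\end{align*}
Combining the three lines gives
\begin{multline*}
\dd|D|^2=2\ip{D_-}{\dd(N-w)}+\dd[N-w]+2\ip{r}{\dd K-Y\dd t}\\
-2\big(\dd\Lambda-\ip{Z}{\dd K}-\ip{Y}{X-Z}\dd t\big),
\end{multline*}
and \eqref{eq:moving} finishes the proof.
\end{proof}

\subsection{Proofs of the main results (Theorems \ref{thm:main} and \ref{thm:stab})}\label{sec:proofmain}
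Fix a sequence $(z_i,y_i)_{i\ge0}$ in $A$ such that the $z_i$ are dense in $D(A)$. The orthogonal projections $Q_m$ onto $\operatorname{span}(e_1,\dots,e_m)$ converge strongly to $P$. Given data $(\xi,N)$ with $N$ continuous, write $Q_mN=\sum_{i\le m}\beta^ie_i$, where $\beta$ is a fixed linear image of $Q_mN$. Let $Z^{m,\delta}$ be the resulting test path. Thus $w=Q_mN$.

\begin{lemma}[Approximation]\label{lem:approx}
Let $(A_n,B_n)\to(A,B)$, all satisfying $\mathcal M$. Let $(X^n,S^n)$ be any solutions for $(A_n,B_n)$ with data $(\xi^n,N^n)$, where $N^n=P_nN^n$. Assume that $\xi^n\to\xi\in C$ in probability and $N^n\to N$, where $N=PN$ is continuous. Then, for all $T$,
\begin{equation}\label{eq:approx}
\lim_{m\to\infty}\limsup_{\delta\to0}\limsup_{n\to\infty}d_T\big((X^n,S^n),(Z^{m,\delta},BZ^{m,\delta})\big)=0.
\end{equation}
Moreover, $(X^n,S^n)$ converges to a solution for $(A,B)$ with data $(\xi,N)$.
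\end{lemma}
\begin{proof}
Choose $(z^n_i,y^n_i)\in A_n$ converging to $(z_i,y_i)$. Fix $m$ and $\delta$, and write $Z=Z^{m,\delta}$. Let $e_i^n,w^n,r^n,Z^n,Y^n$ be the objects of Section \ref{sec:chords} for $A_n$ and these points, built from the same $\beta$ and the same $\xi$. Note that $w^n\to w$.

\medskip\noindent\textbf{Step 1: The test paths converge as $n\to\infty$.}
For all $v\in H$ and $\lambda>0$ we have $J^n_\lambda v\to J_\lambda v$ and $B_nJ^n_\lambda v\to BJ_\lambda v$. Indeed, write $v=z+\lambda y$ with $(z,y)\in A$, note that $J^n_\lambda(z^n+\lambda y^n)=z^n$, and use the uniform Lipschitz bounds.

Fix $\omega$. Then $Z^n_0\to Z_0$, and by \eqref{eq:lip} the functions $Z^n$ and $Y^n$ are bounded on $[0,T]$ uniformly in $n$. Put $\hat Z^n=J^n_1(Z+Y)$ and $\hat Y^n=Z+Y-\hat Z^n$. Then $(\hat Z^n,\hat Y^n)\in A_n$, and $(\hat Z^n,\hat Y^n,B_n\hat Z^n)\to(Z,Y,BZ)$ boundedly and a.e. Hence, with errors $o(1)$ in $L^1(0,T)$,
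\[
\frac{\dd}{\dd t}|Z^n-Z|^2=-2\ip{Z^n-\hat Z^n}{Y^n-\hat Y^n}+o(1)\le-|B_nZ^n-B_n\hat Z^n|^2+o(1).
\]
So $Z^n\to Z$ uniformly on $[0,T]$, and $B_nZ^n\to BZ$ in $L^2(0,T;G)$.

\medskip\noindent\textbf{Step 2: The last term of \eqref{eq:comp} is small, uniformly in $n$.}
Let $\tau$ be the first time at which $|X^n-z^n_0|$ exceeds $R$, and put $\phi=R^{-1}\one_{(0,\tau]}(X^n_--z^n_0)$. On $\{\tau\le T\}$, inequality \eqref{eq:def} gives
\[
R^2\le|\xi^n-z_0^n|^2+2RT|y^n_0|+2R\,\Big|\int_0^\cdot\ip{\phi}{\dd N^n}\Big|^*_T+[N^n]_T.
\]
By (S1), $|X^n|^*_T$ is therefore bounded in probability. By (S1) and Lemma \ref{lem:var}\,b), so is $\Var_T\ip{K^n}{e^n_i}$ for each $i$. The variation on $[0,T]$ of the last term of \eqref{eq:comp} is at most
\[
\zeta^n_\delta=2\sum_{i=1}^m|\beta^i-\beta^{\delta,i}|^*_T\Big(\Var_T\ip{K^n}{e^n_i}+\int_0^T|\ip{Y^n}{e^n_i}|\,\dd t\Big).
\]
By Lemma \ref{lem:var}\,a), the integrals are bounded pathwise, uniformly in $n$ and $\delta$. Thus, for fixed $m$, both $\zeta^n_\delta$ and $|r^n|^*_T$ tend to $0$ in probability as $\delta\to0$, uniformly in $n$.

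\medskip\noindent\textbf{Step 3: Conclusion.}
Lemmas \ref{lem:comp} and \ref{lem:stop} give
\begin{multline*}
\E\Big[1\wedge\sup_{t\le T}\Big(|X^n_t-Z^n_t-r^n_t|^2+\int_0^t|S^n-B_nZ^n|^2\dd u\Big)\Big]\\
\le\E\big[1\wedge|\xi^n-Z^n_0|^2\big]+\E[1\wedge\zeta^n_\delta]+2\|N^n-w^n\|_T.
\end{multline*}
As $n\to\infty$ and then $\delta\to0$, the upper limit of the right-hand side is at most
\[
\E\big[1\wedge|\xi-J_{1/m}\xi|^2\big]+2\|N-Q_mN\|_T.
\]
This tends to $0$ as $m\to\infty$, by (S2) and because $\xi\in C$ and $N=PN$. Together with Steps 1 and 2, this proves \eqref{eq:approx}.

By \eqref{eq:approx}, the sequence $(X^n,S^n)$ is Cauchy. Call its limit $(X,S)$. Again by \eqref{eq:approx}, $X$ is a limit of test paths. So it is continuous and $C$-valued, and \eqref{eq:jump} holds. Given $(z,y)\in A$, write \eqref{eq:def} for $(X^n,S^n)$ and approximating points $(z^n,y^n)\in A_n$. By (S1), all terms converge locally uniformly, almost surely along a subsequence. This gives \eqref{eq:def} for $(X,S)$.
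\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step 1: Existence for continuous $N$.}
We have $(A_\lambda,BJ_\lambda)\to(A,B)$ as $\lambda\to0$. Indeed, if $(z,y)\in A$, then $(z+\lambda y,y)\in A_\lambda$ and $J_\lambda(z+\lambda y)=z$. The equation
\[
X^\lambda_t=\xi-\int_0^tA_\lambda X^\lambda_u\,\dd u+N_t
\]
has a Lipschitz coefficient. By It\^o's formula, $(X^\lambda,BJ_\lambda X^\lambda)$ is a solution for $(A_\lambda,BJ_\lambda)$. By Lemma \ref{lem:approx}, it converges along $\lambda=1/n$ to a solution $(X,S)$.

For $z$ and $\psi$ as in b) and all $x\in H$,
\[
2\ip{A_\lambda x}{x-z}\ge2\ip{A_\lambda x}{J_\lambda x-z}\ge\psi(J_\lambda x,BJ_\lambda x).
\]
Along a subsequence, almost surely, $J_\lambda X^\lambda_t\to X_t$ boundedly on $[0,T]$, because $X_t\in C$. It\^o's formula for $|X^\lambda-z|^2$ and Fatou's lemma now give \eqref{eq:energy}.

\medskip\noindent\textbf{Step 2: Inequality \eqref{eq:two} for any two solutions, if $N'$ is continuous.}
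Here $N$ may have jumps. Build the test paths $Z^{m,\delta}$ from $(\xi',N')$, and apply Lemma \ref{lem:comp} to them and to $(X,S)$. For fixed $m$, Lemma \ref{lem:var} shows that $|r|^*_T$ and the variation on $[0,T]$ of the last term of \eqref{eq:comp} tend to $0$ almost surely as $\delta\to0$.

Apply \eqref{eq:approx} to the constant sequence $(X',S')$. It follows that we can choose $\delta=\delta(m)$ such that, as $m\to\infty$, these two errors tend to $0$ in probability and $(Z^{m,\delta},BZ^{m,\delta})\to(X',S')$ in $d_T$. Since $w=Q_mN'\to N'$, (S1) allows us to pass to the limit in \eqref{eq:comp}. The result is \eqref{eq:two}.

\medskip\noindent\textbf{Step 3: Finitely many jumps.}
Suppose that $N'$ jumps only at finite stopping times $0=\tau_0<\tau_1<\cdots$ that tend to $\infty$. On $[\tau_k,\tau_{k+1})$ define $(X',S')$ by Step 1. We use the filtration $(\F_{\tau_k+t})_t$, the increments after $\tau_k$ of $N'-\sum\Delta N'$, and the initial value $\xi'$ if $k=0$ or the one prescribed by \eqref{eq:jump} if $k\ge1$.

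Let $(X,S)$ be any solution with any input $N$. On the open intervals $(\tau_k,\tau_{k+1})$, Steps 1 and 2 give \eqref{eq:def} and \eqref{eq:energy} for $(X',S')$, as well as \eqref{eq:two}. At the times $\tau_k$ these inequalities reduce to
\[
|X'-z|\le|X'_-+\Delta N'-z|\quad(z\in C),\qquad|X-X'|\le|X_--X'_-+\Delta(N-N')|.
\]
Both hold because $\Pi$ is $1$-Lipschitz.

\medskip\noindent\textbf{Step 4: General inputs.}
Let $(\xi',N')$ be arbitrary. By (S3) there are inputs $N^k=PN^k\to N'$ as in Step 3. The solutions with data $(\xi',N^k)$ form a Cauchy sequence, by \eqref{eq:two} and Lemma \ref{lem:stop}. Call the limit $(X',S')$.

Relation \eqref{eq:jump} passes to the limit because $|\Delta(N^k-N')|^*_T\le[N^k-N']_T^{1/2}$. Inequalities \eqref{eq:def} and \eqref{eq:energy} pass to the limit by (S1) and Fatou's lemma. So does \eqref{eq:two}, in which $(X,S)$ is still an arbitrary solution. Taking equal data in \eqref{eq:two} proves uniqueness, and hence a) and b).

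\medskip\noindent\textbf{Step 5: Proof of c).}
The first claim is Lemma \ref{lem:var}\,b), where the points of $A$ were arbitrary. For the second, fix $(z,y)\in A$. Apply b) with $\psi(x,s)=2\ip{y}{x-z}$ on the closure of the graph of $B$, and $\psi=\infty$ elsewhere.

Finally, let $X=X'$ and choose an orthonormal basis $(v_k)\subset V$ of $\overline V$. Each process $\ip{N-N'}{v_k}=\ip{K-K'}{v_k}$ has finite variation. Thus the measure $\dd[P(N-N')]=\sum_k\dd[\ip{N-N'}{v_k}]$ is purely atomic. By \eqref{eq:two} it dominates $|S-S'|^2\dd t$, so $S=S'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Apply Lemma \ref{lem:approx} with the inputs $P_nN^n$ and $PN$. The limit is $(X,S)$ by uniqueness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:grad}]
Take $G=\{0\}$ and recall that $C=\overline{\{\varphi<\infty\}}$. Existence follows from Theorem \ref{thm:main}\,b) with $\psi=2(\varphi-\varphi(z))$. Conversely, the stated inequality implies \eqref{eq:def}, since $\varphi(X)-\varphi(z)\ge\ip{y}{X-z}$ for $y\in\partial\varphi(z)$.
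\end{proof}

\subsection{Proof of the application (Theorem \ref{thm:sde})}
Below, $M$ denotes a local martingale starting at $0$ that may change from line to line. Consider solutions of \eqref{eq:main} with inputs $\int f\dd t+\int g\,\dd\W$ and $\int f'\dd t+\int g'\dd\W$, and put $U=1+|X-z_*|^2$. Theorem \ref{thm:main}\,a) and b), the latter with $\psi(x,s)=\gamma|s|^2-c(1+|x-z_*|^2)$, give
\begin{align}
\dd|X-X'|^2&\le\big(2\ip{X-X'}{f-f'}+|g-g'|^2-|S-S'|^2\big)\dd t+\dd M,\label{eq:two2}\\
\dd U&\le\big(cU+2\ip{X-z_*}{f}+|g|^2-\gamma|S|^2\big)\dd t+\dd M.\label{eq:energy2}
\end{align}
We first solve the equation with the path argument frozen.

\begin{lemma}\label{lem:frozen}
Let $f_t\in H$ and $g_t(s)\in\mathcal K$ be predictable. Suppose that $g_t$ is $1$-Lipschitz in $s\in G$ and that $|g_t(s)|^2\le\kappa|s|^2+k_t$, where $k\ge0$ is measurable and adapted and $|f|+k$ has locally integrable paths. Then exactly one pair $(X,S)$ solves \eqref{eq:main} with initial value $\xi$ and input $\int f\dd t+\int g_t(S_t)\dd\W_t$. If two such sets of coefficients agree on $(0,\tau]$ for a stopping time $\tau$, then the processes $X$ agree on $[0,\tau]$.
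\end{lemma}
\begin{proof}
In the situation of the last claim, \eqref{eq:two2} bounds $|X-X'|^2_{\cdot\wedge\tau}$ by a local martingale starting at $0$. This martingale is non-negative and therefore vanishes. With Theorem \ref{thm:main}\,c), this also proves uniqueness.

For existence, put
\[
\vartheta_t=\frac1{1+|\xi-z_*|^2}\exp\Big(-\int_0^t(c+|f_u|+k_u)\dd u\Big),\qquad\|S\|^2=\E\int_0^\infty\vartheta_t|S_t|^2\dd t.
\]
The predictable processes with $\|S\|<\infty$ form a Hilbert space, and their paths are locally square integrable. For such an $S$, let $(X,\Phi S)$ be the solution of \eqref{eq:main} with initial value $\xi$ and input $\int f\dd t+\int g_t(S_t)\dd\W_t$. By \eqref{eq:energy2},
\[
\dd(\vartheta U)+\gamma\vartheta|\Phi S|^2\dd t\le\kappa\vartheta|S|^2\dd t+\dd M.
\]
By \eqref{eq:two2}, and because $\vartheta$ is non-increasing,
\[
\dd\big(\vartheta|X-X'|^2\big)+\vartheta|\Phi S-\Phi S'|^2\dd t\le\vartheta|S-S'|^2\dd t+\dd M.
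\]
Localizing and taking expectations yields
\[
\gamma\|\Phi S\|^2\le1+\kappa\|S\|^2,\qquad\|\Phi S-\Phi S'\|\le\|S-S'\|.
\]
So $\Phi$ is a $1$-Lipschitz map of the ball $\{\|S\|^2\le(\gamma-\kappa)^{-1}\}$ into itself. By Browder's theorem \cite{Browder}, every $1$-Lipschitz self-map of a nonempty closed bounded convex subset of a Hilbert space has a fixed point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sde}]
Let $x$ be an adapted c\`adl\`ag process in $C$. The coefficients $f(t,x)$ and $g(t,x,\cdot)$ satisfy the assumptions of Lemma \ref{lem:frozen}. The Lipschitz bound follows from (C1), since $\eta_1(0)=0$, and the growth bounds follow from (C2) and (C4). Let $\Gamma x$ be the first component of the resulting pair. It suffices to show that $\Gamma$ has exactly one fixed point.

\medskip\noindent\textbf{Step 1: Approximate fixed points.}
Fix $\varepsilon\in(0,1]$, and put $\tau_0=0$ and $x^0\equiv\xi$. Given $\tau_k$ and $x^k$, let
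\[
\tau_{k+1}=\inf\Big\{t>\tau_k:\ |(\Gamma x^k)_t-x^k_t|>\varepsilon\Big(1+\int_0^t|f(u,x^k)|\dd u\Big)^{-2}\Big\}.
\]
Let $x^{k+1}$ equal $x^k$ before $\tau_{k+1}$, and equal $(\Gamma x^k)_{\tau_{k+1}}$ from $\tau_{k+1}$ on. By Lemma \ref{lem:frozen}, $\Gamma x^{k+1}=\Gamma x^k$ on $[0,\tau_{k+1}]$. Hence $\Gamma x^k$ and $x^k$ agree at $\tau_k$, and right-continuity gives $\tau_{k+1}>\tau_k$ whenever $\tau_k<\infty$.

Let $\tau_\infty=\lim_k\tau_k$. On $[0,\tau_\infty)$ the limits $\bar X=\lim_kx^k$ and $X=\lim_k\Gamma x^k$ exist and satisfy
\[
|X-\bar X|\le\varepsilon,\qquad\int_0^{\tau_\infty}|X_t-\bar X_t|\,|f(t,\bar X)|\,\dd t\le\varepsilon.
\]
Moreover, $\bar X_t$ is always one of the values $X_u$, $u\le t$. Therefore \eqref{eq:energy2} and (C2) give, for each $k$,
\[
U_{t\wedge\tau_k}\le U_0+2+\int_0^{t\wedge\tau_k}\eta\big(|U|^*_{u^-}\big)(c+\ell_u)\dd u+M_t,\qquad\eta(v)=v+\eta_2(v).
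\]
We have $\int_1^\infty\dd v/\eta(v)=\infty$. Indeed, either $\eta\le2\eta_2$ eventually, or $\eta_2(v)\le v$ for arbitrarily large $v$, and for each such $v$ the integral over $[v/2,v]$ is at least $1/4$. By Lemma \ref{lem:BL}\,a), the variables $|X|^*_{T\wedge\tau_k}$ are bounded in probability, uniformly in $k$ and in $\varepsilon\in\{1/n:n\in\N\}$.

In particular, $X$ and $\bar X$ are almost surely bounded on $[0,T\wedge\tau_\infty)$ for every $T$. So Lemma \ref{lem:frozen} applies to the coefficients that equal $f(t,\bar X)$ and $g(t,\bar X,\cdot)$ on the predictable set $\bigcup_k(0,\tau_k]$ and vanish elsewhere. It provides a c\`adl\`ag process on $[0,\infty)$ that equals $X$ on $[0,\tau_\infty)$. On $\{\tau_\infty<\infty\}$, however, (C4) gives
\[
|X_{\tau_{k+1}}-X_{\tau_k}|\ge\varepsilon\Big(1+\int_0^{\tau_\infty}|f(u,\bar X)|\dd u\Big)^{-2}>0\qquad\text{for all }k,
\]
so there is no left limit at $\tau_\infty$. Hence $\tau_\infty=\infty$ almost surely.

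Taking $\varepsilon=1/n$, we obtain adapted c\`adl\`ag processes $\bar X^n$ and $X^n=\Gamma\bar X^n$ with $|X^n-\bar X^n|\le1/n$. For every $T$, the sequence $|X^n|^*_T$ is bounded in probability.

\medskip\noindent\textbf{Step 2: Cauchy property and uniqueness.}
Fix $R\in\N$, and let $\sigma$ be the first time at which $|X^n|$ or $|X^m|$ exceeds $R$. Put $D=X^n-X^m$ and $\varepsilon=1/n+1/m$. Let $\omega_R$ be the modulus of continuity of $\eta_1$ on $[0,4R^2]$. We use \eqref{eq:two2}, condition (C1) for the paths $\bar X^n$ and $\bar X^m$, and (C4). Since $|D-(\bar X^n-\bar X^m)|\le\varepsilon$, this gives
\[
|D_{t\wedge\sigma}|^2\le\big(4\varepsilon+\omega_R(4R\varepsilon)\big)\int_0^t\ell^R_u\dd u+\int_0^{t\wedge\sigma}\eta_1\big((|D|^*_{u^-})^2\big)\ell^R_u\dd u+M_t.
\]
By Lemma \ref{lem:BL}\,b), $|D|^*_{T\wedge\sigma}\to0$ in probability as $n,m\to\infty$. By Step 1, $\PP[\sigma\le T]\to0$ as $R\to\infty$, uniformly in $n$ and $m$. So $X^n$ and $\bar X^n$ converge ucp to an adapted c\`adl\`ag process $X$ in $C$. The same inequality with $\varepsilon=0$ shows that any two fixed points of $\Gamma$ coincide.

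\medskip\noindent\textbf{Step 3: The limit is a fixed point.}
Pass to a subsequence that converges locally uniformly almost surely. Let $X'=\Gamma X$, and let $S^n$ and $S'$ be the second components belonging to $X^n$ and $X'$. By \eqref{eq:two2}, we have $|X^n_t-X'_t|^2\le\int_0^t(a^n_u)^+\dd u+M_t$, where
\[
a^n_u=2\ip{X^n_u-X'_u}{f(u,\bar X^n)-f(u,X)}+|g(u,\bar X^n,S^n_u)-g(u,X,S'_u)|^2-|S^n_u-S'_u|^2.
\]
For almost every $\omega$, some $R\in\N$ bounds all the paths $X^n$, $\bar X^n$, $X$ and $X'$ on $[0,T]$. Then (C1) gives
\[
a^n_u\le8R\,|f(u,\bar X^n)-f(u,X)|+\ell^R_u\,\eta_1\big((|\bar X^n-X|^*_T)^2\big),\qquad u\le T.
\]
By (C3), (C4) and dominated convergence, $\int_0^T(a^n_u)^+\dd u\to0$ almost surely. Lemma \ref{lem:BL}\,b) with $F=0$ shows that $X^n\to X'$ ucp. Hence $X=\Gamma X$.
\end{proof}

\section{Appendix}
In both examples $B=0$, and $A$ is the normal cone operator of a closed convex set.

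\subsection{Counterexample: The projection $P$ cannot be omitted}
\begin{example}\label{ex:wedge}
Let $N=(W^1,W^2)$ be a planar Brownian motion and $\xi=0$. Put
\[
C_n=\{x\in\R^2:|x_2|\le x_1/n\},\qquad C=[0,\infty)\times\{0\}.
\]
The resolvents are the projections onto these sets, so $A_n\to A$. Normal reflection in a cone with vertex $0$ is orthogonal to the position vector. Thus $|X^n|$ is a Bessel process of dimension $2$ for every $n$, whereas $|X|$ is a Bessel process of dimension $1$. So Theorem \ref{thm:stab} fails if $P_nN^n\to PN$ is replaced by $N^n\to N$.

Uniqueness also fails if $[PN]$ is replaced by $[N]$ in \eqref{eq:def}. Let $R$ be the Bessel process with $\dd R=\dd W^1+\dd t/(2R)$ and $R_0=0$. For $a\ge0$,
\[
\dd(R-a)^2=2(R-a)\dd W^1+(2-a/R)\dd t\le2(R-a)\dd W^1+\dd[N].
\]
Hence $(R,0)$ would be a second solution in $C$.
\end{example}

\subsection{Counterexample: The force can have infinite variation}
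\begin{example}\label{ex:cube}
In $H=\ell^2$ let $C=\prod_k[0,8^{-k}]$, $\xi=0$ and $N=(2^{-k}W^k)_{k\ge1}$, with independent Brownian motions $W^k$. Reflect each coordinate in its interval. Summing the one-dimensional It\^o formulas shows that the resulting process $X$ is the solution. It\^o's formula for $(X^k-8^{-k}/2)^2$ gives
\[
\Var_TK^k\ge2^kT+2\cdot4^k\int_0^T\big(X^k_t-8^{-k}/2\big)\dd W^k_t .
\]
The last term has $L^2$ norm at most $2^{-k}\sqrt T$. Therefore $\Var_TK=\infty$ almost surely, for every $T>0$.
\end{example}

\end{document}
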